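\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\def\GG{{\mathbb G}}
\def\KK{{\mathbb K}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\AA{{\mathbb A}}
\def\DDD{\mathcal{D}}

\begin{document}
\title{Homogeneous varieties and flexibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an arbitrary algebraic variety $X$ with a transitive automorphism group, over $\CC$ or any algebraically closed field of infinite transcendence degree over $\QQ$. We prove that $X$ is quasiprojective, that it is an iterated bundle with flexible fibers over a semi-abelian variety $A$, and that birational $\GG_a$-actions generically span the tangent spaces to the fibers of $X\to A$. It follows that the Albanese fiber of $X$ is stably birational to a smooth affine variety with an infinitely transitive automorphism group. This confirms the Bogomolov--Karzhemanov--Kuyumzhiyan conjecture for all varieties whose automorphism group has an open orbit. We also show that every complex homogeneous variety is an Oka manifold.
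\end{abstract}

\maketitle

\section{Introduction}

Let $\KK$ be an algebraically closed field of infinite transcendence degree over $\QQ$, for example $\KK=\CC$. All varieties are irreducible and separated. A variety $X$ over $\KK$ is \emph{homogeneous} if it is a single orbit of the group $\Aut(X)$.

For homogeneous spaces of algebraic groups there is a classical structure theory. They are quasiprojective, and each of them is fibered over a semi-abelian variety in such a way that the fibers are orbits of a group generated by copies of the additive group $\GG_a$. In the complete case, the Borel--Remmert theorem \cite{BR} gives the product of an abelian variety and a flag variety. However, many homogeneous varieties are not homogeneous spaces, see \cite{ASZ,AZ}. The group $\Aut(X)$ is often infinite-dimensional, and the definition does not provide any algebraic subgroup in it. Our purpose is to extend the structure theory to all homogeneous varieties.

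Denote by $\SAut(X)$ the group generated by all $\GG_a$-actions on $X$. We call a smooth variety $X$ \emph{flexible} if $\SAut(X)$ is transitive on $X$. If $X$ is affine and $\dim X\ge 2$, this holds if and only if the vector fields of $\GG_a$-actions span every tangent space, and then $\SAut(X)$ is \emph{infinitely transitive}, that is, transitive on $m$-tuples of distinct points for every $m$ \cite[Theorem~0.1]{AFKKZ}.

One may ask to what extent flexibility accounts for homogeneity. In the toric case, Arzhantsev \cite{Ar} showed that homogeneous varieties are quasiprojective, and conjectured that the non-degenerate ones are homogeneous under the group generated by root subgroups; see also \cite{AS}. Arzhantsev, Shakhmatov and Zaitseva \cite{ASZ} took up general homogeneous varieties, discussed their rationality properties, and asked whether they are always quasiprojective. Popov \cite[Theorem~5]{Po} proved over uncountable fields that $X$ is unirational if $\Aut(X)$ is generically $2$-transitive and contains a nontrivial connected algebraic subgroup. Recently Perepechko \cite{Pe} proved that the neutral component of $\Aut(X)$ is a torus if $X$ is affine and has no $\GG_a$-actions.

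By a \emph{bundle} we mean a surjective morphism that is locally trivial in the \'etale topology. Following \cite{BKK}, we call a presentation $\KK(X)=E(u)$, where $\KK\subseteq E$ and $u$ is transcendental over $E$, a \emph{cancellation}. It defines the birational $\GG_a$-action $u\mapsto u+s$ on $X$ and the rational vector field $\partial/\partial u$. Several cancellations are \emph{independent} if their vector fields are linearly independent over $\KK(X)$.

\begin{theorem}\label{tmain}
Every homogeneous variety $X$ is quasiprojective and admits a canonical sequence of $\Aut(X)$-equivariant bundles
$$
X=X_0\longrightarrow X_1\longrightarrow\dots\longrightarrow X_r=A
$$
with the following properties.
\begin{enumerate}
\item[(i)] The fibers of each morphism $X_i\to X_{i+1}$ are flexible.
\item[(ii)] The variety $A$ is semi-abelian. The composite $X\to A$ is a bundle, and it is the universal morphism from $X$ to a semi-abelian variety.
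\item[(iii)] There are $\dim X-\dim A$ independent cancellations $\KK(X)=E_j(u_j)$ with $\KK(A)\subseteq E_j$.
\end{enumerate}
\end{theorem}

For instance, on a simply connected complex homogeneous variety, birational $\GG_a$-actions span the tangent space at a general point. This is a birational counterpart, for arbitrary varieties, of the property conjectured in \cite{Ar} for toric ones. It leads to the following version of the Borel--Remmert theorem. Here $\Alb(X)$ is the usual Albanese variety, an abelian variety which is a birational invariant of $X$.

\begin{theorem}\label{tstable}
For every homogeneous variety $X$, the morphism $X\to\Alb(X)$ is a bundle. Its fiber is stably birational to a smooth affine variety $J$ on which $\SAut(J)$ acts infinitely transitively.
\end{theorem}

\begin{corollary}\label{cbkk}
A variety with trivial Albanese variety is stably birational to a homogeneous variety if and only if it is stably birational to a smooth affine variety $J$ with an infinitely transitive action of $\SAut(J)$.
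\end{corollary}

Bogomolov, Karzhemanov and Kuyumzhiyan \cite[Conjecture~1.4]{BKK} expect that every unirational variety has a stable model of the latter kind. Corollary~\ref{cbkk} proves this whenever $\Aut(X)$ has an open orbit, and shows that their conjecture is equivalent to its $1$-transitive form. The fiber in Theorem~\ref{tstable} is in particular unirational. It need not be stably rational, as quotients of connected linear groups by finite subgroups show; see \cite[Section~3]{Po}.

\smallskip

The paper is organized as follows. Section~\ref{s1} deals with families of automorphisms and quotients of homogeneous varieties. In Section~\ref{s2} we obtain one-parameter groups acting on a quotient of $X$ as limits of automorphisms of $X$; this builds on the pole lemma of \cite{Pe}. The main difficulty is that such a limit need not exist on $X$ itself. It is overcome in Section~\ref{s3} by means of the specialization theorem of Kontsevich and Tschinkel \cite{KT}. Theorems~\ref{tmain} and~\ref{tstable} are proved in Sections~\ref{s4} and~\ref{s5}. Section~\ref{s6} treats the Oka property, the fundamental group and the logarithmic Kodaira dimension, and states the problem that we leave open.

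\section{Families of automorphisms and quotients}\label{s1}

A \emph{family} of automorphisms of $X$ over a variety $W$ is an automorphism of $W\times X$ of the form $(w,x)\mapsto(w,g_wx)$. It is \emph{unital} if $g_w=\id$ for some $w$. The members of unital families form a normal subgroup $\Aut^0(X)$ of $\Aut(X)$, see \cite{Ra,Po}.

Let $Y$ be a variety and let $N\subseteq\Aut(Y)$ be generated by a collection of $\GG_a$-subgroups. We use two facts from \cite[Theorems~1 and~3]{Po}; cf.\ \cite[Section~1]{AFKKZ}.
\begin{enumerate}
\item[(N1)] There are members $H_1,\dots,H_m$ of the collection such that $Ny=H_1\cdots H_my$ for all $y\in Y$.
\item[(N2)] Some dense open $N$-invariant subset of $Y$ admits a geometric quotient.
\end{enumerate}
We also use faithfully flat descent in the following form. If $Y\to Y'$ is a smooth surjective morphism of varieties, then any morphism from $Y$ to a variety that is constant on the fibers factors through $Y'$.

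Until the end of Section~\ref{s4}, $X$ is a homogeneous variety. In particular, it is smooth.

\begin{proposition}\label{pqp}
Every homogeneous variety is quasiprojective.
\end{proposition}

\begin{proof}
By a theorem of W{\l}odarczyk \cite{Wl}, extended by Benoist \cite{Be} to all normal varieties, $X$ has only finitely many maximal quasiprojective open subsets. Their intersection is nonempty and $\Aut(X)$-invariant, so it equals $X$.
\end{proof}

\begin{lemma}\label{lbig}
There are a point $x_0\in X$ and a unital family $g$ over a smooth variety $W$ such that the morphism $W\to X$, $w\mapsto g_wx_0$, is dominant.
\end{lemma}

\begin{proof}
The variety $X$ has a model $X'$ over an algebraically closed subfield $\KK'\subset\KK$ of finite transcendence degree over $\QQ$. Take $x_0\in X'(\KK')$. The field $\KK'(X')$ embeds into $\KK$ over $\KK'$, so some point $x\in X$ lies over the generic point of $X'$. An automorphism sending $x_0$ to $x$ is defined over a finitely generated $\KK'$-subalgebra $R\subset\KK$, and we may assume that $R$ is smooth. This gives a family over $\Spec R$ whose orbit map at $x_0$ is dominant. Extend scalars to $\KK$ and multiply the family on the left by the inverse of one of its members.
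\end{proof}

\begin{definition}
A \emph{quotient} of $X$ is a variety $Y$ with an action of $\Aut(X)$ by automorphisms, together with an equivariant surjective morphism $\pi\colon X\to Y$ with irreducible fibers.
\end{definition}

A quotient $Y$ is homogeneous. By generic smoothness and homogeneity, $\pi$ is smooth. By descent, every family on $X$ induces a family on $Y$, which we denote by the same letter.

\begin{lemma}\label{lbundle}
If a quotient $X\to Y'$ factors through a quotient $X\to Y$, then $Y\to Y'$ is a bundle with a homogeneous fiber.
\end{lemma}

\begin{proof}
Take $W$ and $x_0$ as in Lemma~\ref{lbig}. Let $y_0$ be the image of $x_0$ in $Y'$ and let $F\subseteq Y$ be the fiber over $y_0$. The stabilizer of $y_0$ is transitive on $F$. Since $W\to Y'$ is dominant, some locally closed subvariety $U\subseteq W$ is \'etale over $Y'$. The map
$$
U\times F\longrightarrow U\times_{Y'}Y,\qquad (w,y)\mapsto(w,g_wy),
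$$
is an isomorphism. The translates of $U\to Y'$ by $\Aut(X)$ cover $Y'$.
\end{proof}

\begin{lemma}\label{lquot}
Let $Y$ be a quotient of $X$, and let $N\subseteq\Aut(Y)$ be generated by $\GG_a$-subgroups and normalized by $\Aut(X)$. Then the orbit space $Y/N$ is a variety, and it is a quotient of $X$.
\end{lemma}

\begin{proof}
Equip $Y/N$ with the quotient topology and the sheaf of invariant regular functions. Finitely many translates of the open subset from (N2) cover $Y$. So $Y/N$ is an irreducible prevariety, and $\Aut(X)$ acts on it transitively by automorphisms. The complement of the diagonal in its closure in $Y/N\times Y/N$ has dimension less than $\dim Y/N$. Its projection to $Y/N$ is invariant and not dense, hence empty. Thus $Y/N$ is separated. Finally, the $N$-orbits are irreducible, and so are their preimages in $X$, because $X\to Y$ is smooth with irreducible fibers.
\end{proof}

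\begin{lemma}\label{lcomm}
Let $Y$ be a quotient of $X$ and assume that the image $G$ of $\Aut^0(X)$ in $\Aut(Y)$ is commutative. Then $Y$ is a commutative algebraic group on which $G$ acts by translations.
\end{lemma}

\begin{proof}
Let $y_0$ be the image of $x_0$. By Lemma~\ref{lbig}, the orbit $Gy_0$ contains a dense open subset. The $G$-orbits are permuted transitively by $\Aut(X)$, so there is only one. Being commutative, $G$ is simply transitive. Hence $gy_0+y:=gy$ defines a commutative group law on the set $Y$.

Shrink $W$ so that $W\to Y$ is smooth, with open image $U$. The morphisms $(w,y)\mapsto g_wy$ and $w\mapsto g_w^{-1}y_0$ descend to $U\times Y$ and $U$. So addition and inversion are morphisms there. Translating by $G$, we see that they are morphisms everywhere.
\end{proof}

\section{Limit actions}\label{s2}

Let $Y$ be a quotient of $X$, and let $H$ be either $\GG_a$ or the multiplicative group $\GG_m$.

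\begin{definition}\label{dlimit}
An action $\varphi\colon H\times Y\to Y$ is a \emph{limit action} if there are a smooth surface $S$, a closed curve $S_0\subset S$ identified with $H$, and a family $h$ of automorphisms of $X$ over $S\setminus S_0$ with the following property: the induced morphism $(S\setminus S_0)\times Y\to Y$ extends to a morphism $S\times Y\to Y$ that restricts to $\varphi$ on $S_0\times Y$.
\end{definition}

The set of limit actions is invariant under conjugation by $\Aut(X)$. Note that the family $h$ is not required to extend on $X$.

The surfaces we need are obtained by rescaling a curve near a puncture, in the spirit of the Brody--Zalcman reparametrization. Let $D'$ be a smooth affine curve with an \'etale function $t$ that vanishes at exactly one point $d_0$. Let $f$ be a family over $D=D'\setminus\{d_0\}$, and let $k\ge1$. Consider the triples $(c,c',s)\in D'\times D'\times\AA^1$ with
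$$
t(c')=t(c)\bigl(1+s\,t(c)^{k-1}\bigr),\qquad 1+s\,t(c)^{k-1}\ne0.
$$
They form a smooth affine scheme with \'etale coordinates $t=t(c)$ and $s$. Let $S=S(k)$ be its connected component containing the curve $\Delta=\{c=c',\,s=0\}$, and put $S_0=\{t=0\}$. On $S_0$ we have $c=c'=d_0$, while $c,c'\in D$ outside $S_0$. We identify $S_0$ with $\GG_a$ via $s$ if $k\ge2$, and with $\GG_m$ via $1+s$ if $k=1$. Over $S\setminus S_0$ we have the \emph{rescaled family}
$$
h_{(c,c',s)}=f_{c'}\circ f_c^{-1}.
$$

\begin{lemma}\label{lgroup}
Assume that $Y$ is a commutative algebraic group on which $\Aut^0(X)$ acts by translations. If $H\subseteq Y$ is a closed subgroup isomorphic to $\GG_a$ or $\GG_m$, then its cosets are the orbits of a limit action of $H$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lbig}, some smooth curve $D\subseteq W$ dominates a coset of $H$. For $c\in D$, the automorphism $g_c$ acts on $Y$ as a fixed translation composed with the translation by $u(c)$, where $u\colon D\to H\subseteq\AA^1$ is nonconstant. Let $d_0$ be a pole of $u$, of order $n$, on the smooth completion of $D$. After passing to an \'etale neighborhood $D'$ of $d_0$, we may assume that $u=t^{-n}$ with $t$ as above.

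If $H=\GG_a$, take $k=n+1$. The rescaled family acts on $Y$ as the translation by $t^{-n}\bigl((1+st^n)^{-n}-1\bigr)$. This function is regular on $S$ and equals $-ns$ on $S_0$. If $H=\GG_m$, take $k=1$. Then we get the translation by $(1+s)^{-n}$.
\end{proof}

Let $f$ be a family of automorphisms of a smooth variety $Z$ over a smooth variety $W$. Its \emph{velocity} is the regular $1$-form on $W$, with values in the space $\Vect(Z)$ of regular vector fields, defined as follows. To a vector $v\in T_wW$ it assigns the field whose value at $f_wz$ is the derivative of $w\mapsto f_wz$ along $v$. By the K\"unneth formula, the velocity lies in $\Omega^1(W)\otimes\Vect(Z)$. It is compatible with pullbacks of families.

The local nilpotency in the next lemma is due to Perepechko \cite[Section~3]{Pe}. We need the convergence as well.

\begin{lemma}\label{lpole}
Let $Z$ be a smooth quasiaffine variety. Let $f$ be a family on $Z$ over $D=D'\setminus\{d_0\}$ whose velocity has a pole of order $k\ge2$ at $d_0$, and put $S=S(k)$. Then the rescaled family extends to a morphism $S\times Z\to Z$, and its restriction to $S_0\times Z$ is a nontrivial $\GG_a$-action.
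\end{lemma}

\begin{proof}
Write the velocity as $t^{-k}\eta\,dt$, where $\eta\in\KK[D']\otimes\Vect(Z)$ and $\xi:=\eta(d_0)\ne0$. Let $\partial_s$ be the partial derivative in the coordinates $(t,s)$ on $S$. The vector field
$$
\delta=\partial_s+(1+st^{k-1})^{-k}\,\eta(c')
$$
is regular on $S\times Z$. It is tangent to $S_0\times Z$ and restricts there to $\partial_s+\xi$. View $h$ as an automorphism of $(S\setminus S_0)\times Z$. Since $\partial_s\,t(c')=t^k$, the chain rule gives $\partial_s\circ h^*=h^*\circ\delta$. Moreover, $h$ is the identity over $\Delta\setminus S_0$.

Take $a\in\KK[Z]$, and let $m\ge0$ be the least integer such that $b=t^mh^*a$ is regular on $S\times Z$. For all $j\ge0$ we have
$$
(\partial_s^jb)|_{\Delta\times Z}=(t^m\delta^ja)|_{\Delta\times Z}.
$$
Indeed, this holds outside $S_0$, and both sides are regular. The curve $\Delta$ meets $S_0$ at $s=0$. If $m>0$, then all derivatives of the polynomial $b|_{S_0\times Z}\in\KK[Z][s]$ vanish at $s=0$. So $t$ divides $b$, contrary to the choice of $m$. Thus $m=0$, and the same formula yields
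$$
(h^*a)|_{S_0\times Z}=\sum_{j\ge0}\frac{s^j}{j!}\,\xi^j(a).
$$
The left side is a polynomial in $s$. Therefore $\xi$ is locally nilpotent, and $h$ extends to a morphism $S\times Z\to\Spec\KK[Z]$ given by $\exp(s\xi)$ over $S_0$.

The variety $Z$ is an open subscheme of $\Spec\KK[Z]$. The radical ideal $I$ of its complement is $\Aut(Z)$-invariant. For $a\in I$, the element $h^*a\in\KK[S]\otimes\KK[Z]$ takes values in $I$ on $S\setminus S_0$, so it lies in $\KK[S]\otimes I$. Hence the automorphisms $\exp(s\xi)$ preserve $I$, and thus they preserve $Z$.
\end{proof}

\begin{proposition}\label{plimit}
A quotient $Y$ of $X$ without nontrivial limit $\GG_a$-actions is a semi-abelian variety on which $\Aut^0(X)$ acts by translations.
\end{proposition}

\begin{proof}
A connected commutative algebraic group with no subgroup $\GG_a$ is semi-abelian. By Lemmas~\ref{lcomm} and~\ref{lgroup}, it suffices to show that $\Aut^0(X)$ acts on $Y$ through a commutative group. Suppose that it does not. Any two points of a variety lie on an irreducible curve. So there are families $g$ and $g'$ on $X$ over smooth curves $C$ and $B$, with $g_{c_0}=g'_{b_0}=\id$, such that the family of commutators
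$$
f_{(c,b)}=g_c\,g'_b\,g_c^{-1}(g'_b)^{-1}
$$
acts nontrivially on $Y$. This family is the identity over $\{c_0\}\times B$ and over $C\times\{b_0\}$.

\smallskip

{\it Step 1. There is a smooth curve $D\subset C\times B$ over which the velocity of $f$ on $Y$ has a pole of order at least $2$ at a puncture.}

Write the velocity as $\theta_C+\theta_B$ according to the two factors. We have $\theta_B\ne0$, since otherwise $f_{(c,b)}=f_{(c,b_0)}=\id$ on $Y$. Regard $\theta_B$ as a regular function on $C$ with values in $\Omega^1(B)\otimes\Vect(Y)$. It vanishes at $c_0$, so it is nonconstant. Hence it has a pole of some order $m\ge1$ at a point $c_\infty$ of the smooth completion of $C$.

If $\theta_C$ has a pole of order at least $2$ along $\{c_\infty\}\times B$, take $D=C\times\{b\}$ with $b$ general. Otherwise choose a point $b_1\in B$ where the leading coefficient of $\theta_B$ at $c_\infty$ does not vanish. Let $v$ and $w$ be local parameters at $c_\infty$ and $b_1$, and let $D$ be the curve $v=w^2$ near $(c_\infty,b_1)$ with this point removed. On $D$, the form $\theta_C$ has at most a simple pole, while $\theta_B$ has a pole of order $2m$. So $D$ is as required.

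\smallskip

{\it Step 2. After shrinking $D$, the family $f$ lifts to a quasiaffine variety.}

By Proposition~\ref{pqp}, there is an ample line bundle $L$ on $Y$. Consider the line bundle $M=f^*\pr_Y^*L\otimes\pr_Y^*L^{-1}$ on $C\times B\times Y$, and extend it to a product of smooth completions of the three factors. Fix $y_0\in Y$. By the theorem of the cube,
$$
M\cong M_{CB}\otimes M_{CY}\otimes M_{BY}\otimes M_C^{-1}\otimes M_B^{-1}\otimes M_Y^{-1},
$$
where each term is the pullback of the restriction of $M$ to the indicated coordinate subvariety through $(c_0,b_0,y_0)$. On $C\times B\times Y$ all terms except $M_{CB}$ are trivial. Thus, after removing finitely many points from $D$, the bundle $M$ is trivial on $D\times Y$.

Let $Z$ be the complement of the zero section in $L$. It is a smooth quasiaffine variety and a $\GG_m$-torsor over $Y$. A trivialization of $M$ lifts $f|_D$ to a family of $\GG_m$-equivariant automorphisms of $Z$.

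\smallskip

{\it Step 3. Passage to the limit.}

The velocity of the lifted family projects to the velocity of $f|_D$ on $Y$, so it has a pole of some order $k\ge2$. Lemma~\ref{lpole} gives a morphism $S(k)\times Z\to Z$. By continuity it is $\GG_m$-equivariant, so it descends to $S(k)\times Y\to Y$. Since $f$ is a family on $X$, we obtain a limit $\GG_a$-action on $Y$. It is nontrivial, because the action on $Z$ is nontrivial and $\GG_a$ cannot act nontrivially on a fiber $\GG_m$. This contradicts the assumption.
\end{proof}

\section{Birational lifting of limit actions}\label{s3}

Recall the specialization theorem \cite[Theorem~1]{KT}: \emph{if two smooth proper families over a smooth connected curve over a field of characteristic zero have birational generic fibers, then their fibers over any closed point are birational over the residue field of this point.} It is essential here that the field need not be algebraically closed.

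\begin{proposition}\label{plift}
Let $\pi\colon X\to Y$ be a quotient and $\varphi$ a limit action of $H$ on $Y$.
\begin{enumerate}
\item[(a)] There is a birational automorphism $\sigma\colon(s,x)\mapsto(s,\sigma_sx)$ of $H\times X$ with $\pi(\sigma_sx)=\varphi_s\pi(x)$.
\item[(b)] If $H=\GG_a$ and $\varphi$ is nontrivial, then there is a cancellation $\KK(X)=E(u)$ whose birational $\GG_a$-action restricts to $\varphi$ on the subfield $\KK(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take $S$, $S_0$ and $h$ as in Definition~\ref{dlimit}. Let $p,q\colon S\times Y\to Y$ be the projection and the extension of the family $h$. Over $(S\setminus S_0)\times Y$, the pullbacks of $X\to Y$ along $p$ and $q$ are isomorphic: at a point $(e,y)$, the automorphism $h_e$ maps $\pi^{-1}(y)$ onto $\pi^{-1}(h_ey)$.

Let $R$ be the local ring of the divisor $S_0\times Y$ in $S\times Y$. It is a discrete valuation ring with residue field $\KK(H\times Y)$. Lifting a transcendence basis of this field over $\KK$, we get a subfield of $R$ over which $R$ is the local ring of a closed point on a smooth curve. Smooth proper schemes over $R$ extend to a neighborhood of this point, so the specialization theorem applies to them.

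Both $p$ and $q$ are dominant on $S_0\times Y$. Hence they define field embeddings $p^*,q^*\colon\KK(Y)\to R$. The generic fiber of $\pi$ is geometrically integral. Let $P$ be a smooth projective model of it over $\KK(Y)$. The base changes of $P$ along $p^*$ and $q^*$ are smooth and projective over $R$, and we have seen that their generic fibers are birational. Therefore their special fibers are birational over $\KK(H\times Y)$.

On $S_0\times Y$ the morphisms $p$ and $q$ become the projection and $\varphi$. So we have a birational map over $H\times Y$ from $\{(s,y,x):\pi(x)=y\}$ to $\{(s,y,x):\pi(x)=\varphi_sy\}$. Forgetting $y$ identifies both varieties with $H\times X$ and gives $\sigma$.

\smallskip

(b) By Rosenlicht's cross-section theorem, $\KK(Y)=Q(u)$, where $Q$ is the field of invariants and $\varphi_s^*u=u+s$. Spread $P$ out to a smooth family $\mathcal P\to U$ with geometrically integral fibers over a dense open subset $U$ of the $u$-line over $Q$. Put $u'=u+s$, so that $\KK(H\times Y)=Q(u,u')$. By (a), there is a birational map
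$$
\mathcal P\times_QU\dashrightarrow U\times_Q\mathcal P
$$
over the surface $U\times_QU$ with coordinates $(u,u')$. For all but finitely many $\lambda\in\KK$, it restricts over the line $u'=\lambda$ to a birational map $\mathcal P\dashrightarrow U\times_Q\mathcal P_\lambda$ over $U$. This means that $\KK(X)=E(u)$, where $E\supseteq Q$ is isomorphic to the function field of $\mathcal P_\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{tmain}}\label{s4}

For a quotient $Y$ of $X$, let $N(Y)\subseteq\Aut(Y)$ be the group generated by all limit $\GG_a$-actions. By Lemma~\ref{lquot}, $Y/N(Y)$ is again a quotient of $X$.

\begin{lemma}\label{lspan}
At every point of $Y$, the vector fields of limit $\GG_a$-actions span the tangent space to the fiber of $Y\to Y/N(Y)$.
\end{lemma}

\begin{proof}
These fields span an $\Aut(X)$-invariant distribution $\DDD$. By homogeneity, $\DDD$ is a subbundle of the relative tangent bundle. In the notation of Definition~\ref{dlimit}, the set of points of $S$ for which the corresponding morphism $Y\to Y$ maps $\DDD$ into $\DDD$ is closed and contains $S\setminus S_0$. So $\DDD$ is $N(Y)$-invariant. Consequently, the differential of the orbit map $H_1\times\dots\times H_m\to N(Y)y$ from (N1) takes values in $\DDD$. This differential is surjective at a general point, so the rank of $\DDD$ equals the dimension of the fibers.
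\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}]
Quasiprojectivity is Proposition~\ref{pqp}. Put $X_0=X$ and $X_{i+1}=X_i/N(X_i)$. The dimension drops until we reach the first index $r$ with $N(X_r)$ trivial. By Proposition~\ref{plimit}, the variety $A=X_r$ is semi-abelian. By Lemma~\ref{lbundle}, all morphisms $X_i\to X_j$ are bundles. The fibers of $X_i\to X_{i+1}$ are $N(X_i)$-orbits, which proves~(i).

Every morphism from $\AA^1$ to a semi-abelian variety is constant. Hence a morphism from $X_i$ to a semi-abelian variety is constant on $N(X_i)$-orbits and descends to $X_{i+1}$. By induction, any such morphism from $X$ factors uniquely through $A$. This proves~(ii).

For each $i<r$, use Lemma~\ref{lspan} to choose limit $\GG_a$-actions on $X_i$ whose vector fields form a basis of the space of derivations of $\KK(X_i)$ over $\KK(X_{i+1})$. Lift them to cancellations of $\KK(X)$ by Proposition~\ref{plift}(b). The vector fields lifted from $X_i$ vanish on $\KK(X_{i+1})$ and have linearly independent restrictions to $\KK(X_i)$. Restricting a linear relation successively to $\KK(X_{r-1}),\KK(X_{r-2}),\dots,\KK(X_0)$, we see that all these cancellations are independent. There are $\dim X-\dim A$ of them, and their vector fields vanish on $\KK(A)$. This proves~(iii).
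\end{proof}

\begin{remark}
The transcendence degree of $\KK$ was used only in Lemma~\ref{lbig}. By \cite[Theorem~1]{Po}, the conclusion of that lemma holds over any algebraically closed field if $\Aut^0(X)$ is transitive. So, over any algebraically closed field of characteristic zero, Theorem~\ref{tmain} applies to all $\Aut^0(V)$-orbits on an arbitrary variety $V$.
\end{remark}

\section{Infinitely transitive models}\label{s5}

The idea that cancellations produce infinitely transitive stable models comes from \cite{BKK}, and the use of cylinders on torsors from \cite{APS}. We prove the version that we need.

\begin{proposition}\label{pmodel}
A variety of dimension $n\ge1$ with $n$ independent cancellations is stably birational to a smooth flexible affine variety of dimension at least $2$.
\end{proposition}

\begin{proof}
{\it Step 1. A model covered by cylinders.} Let $E_j(u_j)$ be the cancellations, and let $\overline Z_j$ be a smooth projective model of $E_j$. Choose a smooth projective model of our variety with birational morphisms to all $\overline Z_j\times\PP^1$. The $j$th morphism is an isomorphism over the complement of a closed subset of codimension at least $2$, and this subset does not dominate $\overline Z_j$. So the model contains open subsets $U_j=Z_j\times\AA^1$, where $Z_j$ is affine and $u_j$ is the coordinate on $\AA^1$. Let $U$ be their union. Since $U$ is smooth and $U_j$ is affine, $U\setminus U_j$ is the zero set of a section $e_j$ of a line bundle $L_j$ on $U$.

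\smallskip

{\it Step 2. A flexible quasiaffine model.} Let $V$ be the fiber product over $U$ of the complements of the zero sections in the bundles $L_j^{-1}\oplus L_j^{-1}$, $j=1,\dots,n$. It is birational to $U\times\AA^{2n}$. The group $(\SL_2)^n$ acts on $V$ and is transitive on the fibers over $U$. Pairing $e_j$ with the two summands gives regular functions $F_j,F_j'$ on $V$. The principal open subsets defined by these functions are quasiaffine and cover $V$. So $V$ is quasiaffine.

All line bundles on $U_j$ come from $Z_j$. Hence the translations in $u_j$ lift to a $\GG_a$-action on the preimage of $U_j$ in $V$. Let $\partial_j$ be its vector field. The section $e_j$ has no zeros on $U_j$, so it is constant along $\AA^1$, and $F_j$ is invariant. For large $l$, the field $F_j^l\partial_j$ defines a locally nilpotent derivation of $\KK[V]$ with image in the ideal $(F_j)$. The resulting action on $\Spec\KK[V]$ preserves $V_{F_j}$ and fixes the zero set of $F_j$ pointwise, so it preserves $V$.

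These actions, together with the $\GG_a$-subgroups of $(\SL_2)^n$, span the tangent space of $V$ at a general point. Therefore $\SAut(V)$ has an open orbit $O$, which is a flexible quasiaffine variety.

\smallskip

{\it Step 3. An affine model.} We apply Jouanolou's trick. Every nontrivial $\GG_a$-action on $O$ has a nonzero invariant $f\in\KK[O]$ such that $O_f$ is affine and equivariantly isomorphic to a cylinder $Z\times\AA^1$. Indeed, the ideal of the complement of $O$ in $\Spec\KK[O]$ is stable and nonzero, so it contains a nonzero invariant. This gives an invariant affine principal open subset, which we shrink using a local slice.

At a general point of $O$, the directions of such cylinders containing the point span the tangent space. By homogeneity, this holds at every point, and then finitely many cylinders $O_{f_i}=Z_i'\times\AA^1$, $i=1,\dots,m$, suffice for all points. Put
$$
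J=\{(x,w)\in O\times\AA^m:\ f_1(x)w_1+\dots+f_m(x)w_m=1\}.
$$
We have $J_{f_i}\cong O_{f_i}\times\AA^{m-1}\cong Z_i'\times\AA^m$. These open subsets are affine, and the $f_i$ generate the unit ideal of $\KK[J]$. So $J$ is a smooth affine variety birational to $O\times\AA^{m-1}$. After multiplication by a large power of $f_i$, the $m$ coordinate vector fields on $Z_i'\times\AA^m$ become locally nilpotent derivations of $\KK[J]$. Taken over all $i$, they span every tangent space of $J$. Thus $J$ is flexible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tstable}]
Let $T$ be the maximal torus of $A$. By Theorem~\ref{tmain}(ii), we have $\Alb(X)=A/T$. Automorphisms of $A$ permute the cosets of $T$, so $A/T$ is a quotient of $X$. By Lemma~\ref{lbundle}, $X\to A/T$ is a bundle with a homogeneous fiber $F$. The variety $F$ is an iterated bundle with flexible fibers over $T$, so every morphism from $F$ to an abelian variety is constant. Replacing $X$ by $F$, we may assume that $A$ is a torus.

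Let $n=\dim X$. Take the limit $\GG_a$-actions on $X_0,\dots,X_{r-1}$ chosen in the proof of Theorem~\ref{tmain}. Add the limit $\GG_m$-actions on $X_r=A$ that Lemma~\ref{lgroup} provides for the coordinate subgroups of $A$. This gives $n$ actions, with vector fields $\xi_1,\dots,\xi_n$ on the respective quotients. By Proposition~\ref{plift}(a), they lift to birational automorphisms $\sigma^{(1)},\dots,\sigma^{(n)}$ of $\AA^1\times X$ that preserve the coordinate $s$ on $\AA^1$.

The field $\KK(X)(s)$ has the obvious cancellation, with vector field $\partial_s$. Its image under $\sigma^{(j)}$ is a cancellation with vector field $\partial_s+\theta_j$, where $\theta_j(s)=0$. The field $\theta_j$ projects to $\xi_j$ in the additive case and to $s^{-1}\xi_j$ in the multiplicative case. As in the proof of Theorem~\ref{tmain}(iii), the fields $\theta_1,\dots,\theta_n$ are linearly independent. So $\AA^1\times X$ has $n+1$ independent cancellations. It remains to apply Proposition~\ref{pmodel} and \cite[Theorem~0.1]{AFKKZ}.
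\end{proof}

Corollary~\ref{cbkk} follows, since the Albanese variety is a stable birational invariant.

\section{Complex homogeneous varieties}\label{s6}

A complex manifold $X$ is an \emph{Oka manifold} if every holomorphic map to $X$ from a neighborhood of a compact convex set in $\CC^m$ can be approximated on this set by holomorphic maps $\CC^m\to X$. We use the following facts, see \cite[Section~5.6]{Fo}. Complex Lie groups and their homogeneous spaces are Oka (Grauert). Manifolds with a dominating spray are Oka (Gromov). A holomorphic fiber bundle with an Oka base and an Oka fiber has an Oka total space.

For homogeneous spaces of algebraic groups, assertion (c) below is due to Brion and Zhang \cite{BZ}.

\begin{corollary}
Let $X$ be a homogeneous variety over $\CC$.
\begin{enumerate}
\item[(a)] $X$ is an Oka manifold.
\item[(b)] The homomorphism $\pi_1(X)\to\pi_1(A)$ is surjective with finite kernel. In particular, $\pi_1(X)$ has a finite commutator subgroup, and the conditions $b_1(X)=0$, $|\pi_1(X)|<\infty$ and $\dim A=0$ are equivalent.
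\item[(c)] Either $X$ is a semi-abelian variety, or its logarithmic Kodaira dimension is $-\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
The morphisms $X_i\to X_{i+1}$ are holomorphic fiber bundles with connected fibers. Let $F$ be one of these fibers. By Lemma~\ref{lspan}, finitely many $\GG_a$-actions span all tangent spaces of $F$. Their composition $\CC^m\times F\to F$ is a dominating spray, so $F$ is Oka. Since $A$ is Oka, (a) follows by descending induction on $i$.

By (N1), there is a surjective morphism from an affine space to $F$. A dominant morphism of smooth varieties induces a map of fundamental groups whose image has finite index. So $\pi_1(F)$ is finite. The exact homotopy sequences now give (b), because $\pi_1(A)$ is free abelian and is trivial only if $A$ is a point.

If $X\ne A$, then $X$ admits a nontrivial $\GG_a$-action. Hence it contains an open cylinder $Z\times\AA^1$, which gives (c).
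\end{proof}

Every $\GG_a$-action on $X$ itself is a limit action, so $X_1=X/\SAut(X)$. Theorem~\ref{tmain}(iii) says that one step leads from $X$ to $A$ if birational $\GG_a$-actions are allowed. The lifting in Proposition~\ref{plift} is only birational, and we do not know whether regular actions suffice.

\begin{problem}
Is $r\le1$ for every homogeneous variety? In particular, is every simply connected complex homogeneous variety flexible?
\end{problem}

\end{document}
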